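\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\qed{\hfill$\square$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\Y}{\mathcal Y}

\title{Central configurations in the spatial six-body problem:\\ finiteness for generic masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that six bodies with Newtonian attraction have only finitely many non-planar central configurations, up to similarity, for all positive masses outside a proper algebraic subset. In three-dimensional space this was previously known for at most five bodies. The proof uses no computer assistance.
\end{abstract}

\textbf{keywords:} central configurations, finiteness, generic masses, valuations

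\tableofcontents

\section{Introduction}

A central configuration (CC) is an arrangement of $n$ point masses in which the gravitational acceleration of each body is the same negative multiple of its position relative to the center of mass. CCs generate the homothetic solutions of the $n$-body problem and describe the limiting shapes at total collision. We call a CC \emph{non-planar} if its affine span has dimension at least $3$.

This paper concerns one question: is the number of non-planar CCs of six bodies finite? We answer it for generic masses.

\subsection{The state of the art}

Chazy \cite{Ch} and Wintner \cite{W} conjectured that any positive masses admit finitely many CCs up to similarity. The planar case is Smale's sixth problem \cite{Sm}. With a negative mass the statement is false \cite{R}.

Moulton \cite{Mou} settled the collinear case. In the plane, finiteness was proved by Hampton and Moeckel \cite{HM} for $n=4$, and by Albouy and Kaloshin \cite{AK} for $n=5$ outside a set of masses of codimension two. The recent preprints \cite{CT5,LL5,T} remove this exceptional set. For six bodies in the plane, Chen and Tong \cite{CT6} have announced generic finiteness, building on the symbolic computations of Chang and Chen \cite{CC}.

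Less is known in space. The closest earlier result is Moeckel's theorem \cite{M01} that generic masses have finitely many CCs of dimension $n-2$, which covers five bodies in $\mathbb R^3$. For these five bodies, Hampton and Jensen \cite{HJ} made the exceptional masses explicit, and Liu and Liu \cite{LLD} treat all positive masses. These results use the fact that a certain symmetric matrix $S$ has rank one. For six bodies in $\mathbb R^3$ its rank may be two (see \cite{D} for the general theory), and Moeckel's dimension count no longer applies.

For equal masses, Moczurad and Zgliczy\'nski gave complete computer assisted listings for $n=5,6,7$ in the plane \cite{MZ1} and for $n=5,6$ in space \cite{MZ2}. To our knowledge, generic finiteness in $\mathbb R^3$ was not known for any $n\geqslant6$.

\subsection{The main results}

We call positive masses \emph{generic} if they are algebraically independent over $\Q$.

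\begin{theorem}\label{thm:main}
Six bodies with generic masses have finitely many non-planar CCs up to similarity.
\end{theorem}

\begin{theorem}\label{thm:alg}
There are a nonzero polynomial $\Delta\in\mathbb Z[m_1,\dots,m_6]$ and a number $n_0$ such that all positive masses with $\Delta(m)\ne0$ have at most $n_0$ non-planar CCs up to similarity.
\end{theorem}

Together with the planar result announced in \cite{CT6}, which we do not use, this gives the Chazy--Wintner conjecture for six generic masses in every dimension. We do not compute $\Delta$, and we do not settle the problem for the masses with $\Delta(m)=0$ or for $n\geqslant7$.

As in \cite{HM,AK}, we continue a hypothetical curve of CCs into the complex domain and study its poles. The critical value of the potential is constant on such a curve. Comparing its real value with its value at a pole is an idea used in \cite{AK,LL5,CT6}. We use in addition that, for generic masses, the six \emph{derivatives of the critical value with respect to the masses} are constant. From these constants we build a function $\nu$ which has no poles and vanishes wherever a mutual distance does. Thus $\nu=0$, and this forces $S$ into one of two special forms. Each is excluded using the real branch of the curve.

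Section~\ref{sec:eq} contains the equations and the constants. Section~\ref{sec:places} sets up the analysis at the poles, and Section~\ref{sec:tests} collects four exclusion tests. In Section~\ref{sec:nu} we prove that $\nu=0$. Section~\ref{sec:end} treats the two special forms and completes the proofs.

\section{Equations for central configurations}\label{sec:eq}

Let $q_1,\dots,q_6\in\mathbb R^d$ be distinct, $r_{ij}=|q_i-q_j|$ and $M=\sum m_i$, and let $c$ be the center of mass. A CC is a solution of
\[
\lambda(q_i-c)=\sum_{j\ne i}\frac{m_j(q_i-q_j)}{r_{ij}^3},\qquad i=1,\dots,6.
\]
Necessarily $\lambda>0$, and after a dilation $\lambda=M$. Such a \emph{normalized} CC satisfies
\begin{equation}\label{eq:cc}
\sum_{j\ne i}m_js_{ij}(q_i-q_j)=0,\qquad s_{ij}=r_{ij}^{-3}-1 .
\end{equation}
Two normalized CCs are similar exactly when they have the same mutual distances.

\subsection{Some identities}

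Define $s_{ii}$ by $\sum_jm_js_{ij}=0$. Let $S=(s_{ij})$, and let $\Y$ be its column space. Put
\[
U_i=\sum_{j\ne i}\frac{m_j}{r_{ij}},\qquad I_i=\sum_jm_jr_{ij}^2,\qquad g_i=U_i-I_i,
\]
\[
\ell(x)=\frac1M\sum_jm_jI_jx_j,\qquad \nu=\ell(g).
\]
The next lemma is a form of the equations of Albouy and Chenciner \cite{AC}; see also \cite{Ml}.

\begin{lemma}\label{lem:id}
For a non-planar normalized CC, $\operatorname{rank}S\leqslant2$ and $g=Sa$, where $a_j=m_jI_j/M$. Every $x\in\Y$ satisfies
\begin{equation}\label{eq:rows}
\sum_jm_jx_j=0,\qquad \sum_jm_jr_{ij}^2x_j=\ell(x)\quad(i=1,\dots,6).
\end{equation}
\end{lemma}
\textbf{Proof:}
We have $\sum_jm_js_{kj}=0$ and, by (\ref{eq:cc}), $\sum_jm_js_{kj}q_j=0$. So $\dim\ker S\geqslant4$, and the first identity in (\ref{eq:rows}) holds. Moreover
\[
\sum_jm_jr_{ij}^2s_{jk}=\sum_jm_j|q_j|^2s_{jk}
\]
does not depend on $i$, and for $i=k$ it equals $g_k$. Thus for $x=Sb$ we have $\sum_jm_jr_{ij}^2x_j=g\cdot b$. Averaging over $i$ with weights $m_i/M$ gives $g\cdot b=\ell(x)=a\cdot Sb$ for all $b$. \qed

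\subsection{Six conservation laws}

Normalized CCs are the critical points of
\[
W=\sum_{i<j}m_im_j\Big(\frac1{r_{ij}}+\frac{r_{ij}^2}2\Big).
\]
Put $\psi_i=\partial W/\partial m_i=U_i+I_i/2$. Then
\begin{equation}\label{eq:UI}
U_i=\tfrac13(g_i+2\psi_i),\qquad I_i=\tfrac23(\psi_i-g_i).
\end{equation}

\begin{lemma}\label{lem:psi}
If the masses are generic, then at every normalized CC the numbers $\psi_i$ are algebraic over $\Q(m_1,\dots,m_6)$.
\end{lemma}
\textbf{Proof:}
Let $\partial$ be a derivation of the field $\mathbb R$. Since $\nabla_qW=0$, the chain rule gives $\partial W=\sum_i\psi_i\,\partial m_i$. So the number $W$ is killed by all derivations over $\Q(m)$, and is therefore algebraic over $\Q(m)$. Now choose $\partial$ with $\partial m_j=\delta_{ij}$. It preserves the algebraic closure of $\Q(m)$ in $\mathbb R$, and $\psi_i=\partial W$. \qed

\section{A curve of central configurations and its singular places}\label{sec:places}

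From now on the masses are generic, and we suppose that Theorem~\ref{thm:main} fails. By a \emph{mass relation} we mean a nontrivial polynomial relation between the masses with algebraic coefficients. Any mass relation is a contradiction.

The distance vectors of non-planar normalized CCs form an infinite semialgebraic set. It contains a nonconstant arc $t\mapsto(r_{ij}(t))$ whose coordinates are real analytic and algebraic \cite{BCR}. We regard the $r_{ij}$ as elements of the algebraic closure $K$ of $\C(t)$. Lemma~\ref{lem:id} consists of rational identities, so it holds over $K$. By Lemma~\ref{lem:psi} the $\psi_i$ take countably many values on the arc, so \emph{they are constant}.

\begin{lemma}\label{lem:forms}
Over $K$ one of the following holds.
\begin{itemize}
\item[(a)] $\nu\ne0$ and $S=\eta\eta^T+gg^T/\nu$, with $\eta\in\Y$ and $\ell(\eta)=0$.
\item[(b)] $\nu=0$, $g\ne0$ and $S=gh^T+hg^T$, with $h\in\Y$ and $\ell(h)=1$. The $h_i$ are real rational functions of the distances.
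\item[(c)] $g=0$ and $\ell$ vanishes on $\Y$.
\end{itemize}
\end{lemma}
\textbf{Proof:}
Recall that $g=Sa$, $\ell(x)=a\cdot x$ and $\nu=a\cdot Sa$. This gives (c) when $g=0$. If $\nu\ne0$, then $S-gg^T/\nu$ kills $a$ and $\ker S$. So it has rank at most one, which gives (a).

If $\nu=0$ and $g\ne0$, choose $b$ with $g\cdot b=1$. After subtracting a multiple of $a$ we have $b\cdot Sb=0$. Put $h=Sb$. Then $S-gh^T-hg^T$ kills $a$, $b$ and $\ker S$, which together span $K^6$. \qed

A \emph{place} is a nontrivial non-archimedean absolute value $\|\cdot\|$ on $K$ which is trivial on $\C$. It measures the order of Puiseux expansions at a point of the curve. An element with norm at most $1$ at every place is constant.

If $\|f\|\leqslant1$, we write $\bar f\in\C$ for the residue of $f$. We write $f\equiv f'$ if $\|f-f'\|<1$. Vectors and matrices carry the maximum norm. The \emph{leading part} of a nonzero vector or matrix is its residue after division by an entry of largest norm.

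A pair $\{i,j\}$ is \emph{short} if $\|r_{ij}\|<1$ and \emph{long} if $\|r_{ij}\|>1$. A place is \emph{singular} if it has a short pair. Singular places exist, because some $1/r_{ij}$ is not constant. By (\ref{eq:UI}),
\begin{equation}\label{eq:nonsing}
\|g\|\leqslant1,\quad\|I\|\leqslant1,\quad\|\nu\|\leqslant1\qquad\text{at every non-singular place.}
\end{equation}

At a singular place let $\eps$ be one of the distances of smallest norm, and put
\[
\tau=1/\|\eps\|>1,\qquad \sigma_{ij}=\overline{\eps^3s_{ij}},\qquad \vr_{ij}=\overline{\eps/r_{ij}}\quad(i\ne j),\qquad \vr_{ii}=0 .
\]
The matrix $(\sigma_{ij})$ is nonzero, $\sum_jm_j\sigma_{ij}=0$, and $\vr_{ij}^3=\sigma_{ij}$ for $i\ne j$. If a pair is not short, then $\sigma_{ij}=0$. If it is long, then $s_{ij}\equiv-1$. Finally, (\ref{eq:UI}) gives $\|g\|\leqslant\tau$ and
\begin{equation}\label{eq:U}
\sum_jm_j\vr_{ij}=\tfrac13\,\overline{\eps g_i},\qquad i=1,\dots,6.
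\end{equation}

\section{Exclusion tests for singular places}\label{sec:tests}

Below, $\zeta$ and $\zeta_{ij}$ denote cube roots of unity, and $u_i=m_i^{-2}$.

\subsection{The rank one test}

\begin{lemma}\label{lem:one}
There do not exist a nonempty set $A$ of bodies, nonzero numbers $x_i\in\C$ $(i\in A)$, cube roots $\vr_{ij}=\vr_{ji}$ of $x_ix_j$, and $\lambda\in\C$ such that
\[
\sum_{i\in A}m_ix_i=0,\qquad \sum_{j\in A\setminus\{i\}}m_j\vr_{ij}=\lambda x_i\quad(i\in A).
\]
\end{lemma}
\textbf{Proof:}
Choose $t_i$ with $t_i^3=m_i^3x_i$. Then $m_im_j\vr_{ij}=\zeta_{ij}t_it_j$, and the equations become
\[
\sum_iu_it_i^3=0,\qquad \sum_{j\ne i}\zeta_{ij}t_j=\lambda u_it_i^2 .
\]

Suppose $\lambda=0$. We bound a rank by reduction modulo a prime, a standard device in combinatorics. Modulo the prime $1-e^{2\pi i/3}$, the matrix $(\zeta_{ij})$ with zero diagonal is the all-ones matrix minus the identity. So its rank is at least $|A|-1$, and $t$ is proportional to a vector with algebraic entries. Then $\sum u_it_i^3=0$ is a mass relation.

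If $\lambda\ne0$, rescale $t$ so that $\lambda=1$. Then $t$ is a critical point of
\[
\Psi=\sum_{i<j}\zeta_{ij}t_it_j-\tfrac13\sum_iu_it_i^3,
\]
and the critical value is $\frac16\sum u_it_i^3=0$. Applying a derivation of $\C$ with $\partial u_j=\delta_{ij}$ to $\Psi=0$ gives $t_i^3=0$, a contradiction. \qed

\subsection{The test based on moments}

\begin{lemma}\label{lem:mom}
Let $x,z\in\C^6$ with $z\ne0$ satisfy
\begin{equation}\label{eq:mom}
\sum m_ix_i=\sum m_iz_i=\sum m_ix_iz_i=\sum m_iz_i^2=0 .
\end{equation}
Then the $z_i$ take at least three distinct nonzero values. If $x$ is not a multiple of $z$, then the pairs $(x_i,z_i)$ take at least four distinct nonzero values.
\end{lemma}
\textbf{Proof:}
Merging bodies with equal values keeps the masses positive. The first claim now follows from the Vandermonde determinant.

If only three nonzero pairs occur, we may work in $\C^3$ with the form $\sum m_ix_iz_i$. The orthogonal complement of $(1,1,1)$ is a nondegenerate plane, and it contains $x$ and $z$. In such a plane, only the multiples of the isotropic vector $z$ are orthogonal to $z$. \qed

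\subsection{The test based on lines}

Fix a singular place. Suppose that $y_1,\dots,y_6\in K^2$ satisfy
\begin{equation}\label{eq:y}
\|y_i\|\leqslant1,\qquad\sum m_i\bar y_i=0,\qquad \bar y_1,\dots,\bar y_6\ \text{span }\C^2 .
\end{equation}
Put $N=\{i:\bar y_i\ne0\}$ and $Z=\{j:\bar y_j=0\}$. Clearly $|N|\geqslant3$.

\begin{lemma}\label{lem:lines}
For $j\in Z$ let $\pi_j\in K^3$ satisfy $1\leqslant\|\pi_j\|<\tau^3$ and $r_{ij}^{-3}=\pi_j\cdot(1,y_i)$ for all $i\in N$. Let $p_j$ be the leading part of $\pi_j$, and let
\[
L_j=\{y\in\C^2:p_j\cdot(1,y)=0\},
\]
which is a line or is empty. Let $i\in N$.
\begin{itemize}
\item[(a)] No $L_j$ contains all the points $\bar y_k$, $k\in N$.
\item[(b)] If $\{i,j\}$ is long, then $\bar y_i\in L_j$.
\item[(c)] If $\eps\sum_{j\in Z}m_jr_{ij}^2\pi_j\equiv v_i\in\C^3\setminus\{0\}$, then $\bar y_i\in L_j$ for some $j\in Z$. If there is only one such $j$, then $v_i$ is proportional to $p_j$.
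\end{itemize}
\end{lemma}
\textbf{Proof:}
By (\ref{eq:y}) the vectors $(1,\bar y_k)$, $k\in N$, span $\C^3$. This gives (a). If $\bar y_i\notin L_j$, then $\|r_{ij}^{-3}\|=\|\pi_j\|\geqslant1$ and $\|\eps r_{ij}^2\pi_j\|=\|\pi_j\|^{1/3}/\tau<1$. This gives (b) and (c). \qed

\subsection{The test based on blocks}

We call vectors $y_i$ as in (\ref{eq:y}) a \emph{frame} if there are a nondegenerate symmetric bilinear form $B$ and a linear form $\kappa$ on $\C^2$ such that, for all $i,j$,
\begin{equation}\label{eq:frame}
\eps^3s_{ij}=B(y_i,y_j),\qquad \sum_km_kr_{ik}^2y_k\equiv0,\qquad \sum_km_k\vr_{ik}=\kappa(\bar y_i).
\end{equation}
For a frame, Lemma~\ref{lem:lines} applies with $\pi_j=(1,\eps^{-3}B(y_j,\cdot))$.

We partition $N$ into \emph{blocks}, using lines through the origin. An isotropic block consists of the bodies with $\bar y_i$ on one $B$-isotropic line. Any other block has the form $X\cup X'$, where $X$ and $X'$ are the sets of bodies on two orthogonal non-isotropic lines. A pair in $N$ which is not short has $B(\bar y_i,\bar y_j)=0$. So it lies in an isotropic block, or joins $X$ to $X'$.

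\begin{lemma}\label{lem:blocks}
For a frame the following hold.
\begin{itemize}
\item[(a)] $N$ is not a single block. Every line through the origin misses $\bar y_i$ for at least two $i\in N$.
\item[(b)] If $Z=\emptyset$, all bodies belonging to non-short pairs lie in one block. If such pairs exist and this block is $X\cup X'$, then $|X|,|X'|\geqslant2$.
\item[(c)] Let $Z=\{6\}$ and $\rho=\max_{i,j\in N}\|r_{ij}^2\|\geqslant\max(1,\|I\|)$. After relabeling, there is a block with $X=\{1,2\}$ and $X'=\{3,4\}$, and $\|r_{ij}^2\|=\rho$ for all $i\in X$, $j\in X'$.
\end{itemize}
\end{lemma}
\textbf{Proof:}
The second statement in (a) follows from (\ref{eq:y}), and it excludes a single isotropic block. If $N=X\cup X'$, write $\bar y_i=x_iw$ for $i\in X$, with $B(w,w)=1$. Then $\sum_Xm_ix_i=0$, and (\ref{eq:frame}) contradicts Lemma~\ref{lem:one} with $A=X$.

Now take a block containing a non-short pair. In case (c), take one containing a pair with $\|r_{ij}^2\|=\rho$. Let $E$ be the leading part of the matrix $(r_{ij}^2)$ restricted to this block. Pairs joining the block to the rest of $N$ are short. In case (c) we also have $\|y_6\|<1$, and $\|r_{i6}^2\|\leqslant\rho$ by the definition of $I_i$. So (\ref{eq:frame}) gives
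\[
\sum_jE_{ij}m_j\bar y_j=0 .
\]
Hence no row of $E$ has exactly one nonzero entry. For a block $X\cup X'$ this gives $|X|,|X'|\geqslant2$. An isotropic block also has at least four bodies. Indeed, otherwise $E$ is a $3\times3$ matrix with determinant $2E_{12}E_{13}E_{23}\ne0$.

So there is only one such block, which proves (b). In case (c), part (a) shows that the block is non-isotropic with exactly four bodies. Then all four entries of $E$ between $X$ and $X'$ are nonzero. \qed

\section{The reduction to $\nu=0$}\label{sec:nu}

\begin{theorem}\label{thm:nu}
The function $\nu$ vanishes identically.
\end{theorem}
\textbf{Proof:}
We show that $\|\nu\|<1$ at every singular place. By (\ref{eq:nonsing}), $\nu$ is then constant, and it is zero because singular places exist.

Suppose $\|\nu\|\geqslant1$ at a singular place, and use Lemma~\ref{lem:forms}(a). Since $\|gg^T/\nu\|\leqslant\tau^2$, we have $\|\eta\|=\tau^{3/2}$. Put
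\[
y_i=(\eps^{3/2}\eta_i,\ \eps g_i),\qquad \bar y_i=(x_i,z_i).
\]
Then $\sigma_{ij}=x_ix_j$ and $\sum m_ix_i=\sum m_iz_i=0$. By (\ref{eq:U}), $x_i=0$ implies $z_i=0$. By (\ref{eq:U}) and Lemma~\ref{lem:one}, $z$ is not a multiple of $x$. So (\ref{eq:y}) holds, with $N=\{i:x_i\ne0\}$. From $\eps I_i\equiv-\frac23z_i$ and $\ell(\eta)=0$ we get
\begin{equation}\label{eq:nu}
\sum m_ix_iz_i=0,\qquad \eps^2\nu\equiv-\frac2{3M}\sum m_iz_i^2 .
\end{equation}

Put $\pi_j=(1,\ \eps^{-3/2}\eta_j,\ g_j/(\eps\nu))$. For $j\in Z$ these vectors satisfy the assumptions of Lemma~\ref{lem:lines}. By (\ref{eq:rows}),
\[
\eps\sum_jm_jr_{ij}^2\pi_j=(\eps I_i,0,1).
\]
For distinct $i,j\in N$, the $j$-th term has residue
\[
(0,\ m_jx_j/\vr_{ij}^2,\ 0)=(0,\ m_j\vr_{ij}/x_i,\ 0).
\]
Using (\ref{eq:U}), we obtain for every $i\in N$
\begin{equation}\label{eq:v}
\eps\sum_{j\in Z}m_jr_{ij}^2\pi_j\equiv v_i:=\Big(-\frac{2z_i}3,\ -\frac{z_i}{3x_i},\ 1\Big).
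\end{equation}

\emph{Case 1: $\sum m_iz_i^2\ne0$.} Then $\|\nu\|=\tau^2$. So for $j\in Z$ the third coordinate of $\pi_j$ has norm less than $1$, and $L_j$ is empty or a line $x=\mathrm{const}$.

Let $i\in N$. The third coordinate of (\ref{eq:v}) shows that $\|\eps r_{ij}^2\|>1$ for some $j\in Z$. The first coordinate shows that there are at least two such $j$. For both of them $\bar y_i\in L_j$, by Lemma~\ref{lem:lines}(b). Since $\sum m_ix_i=0$, the $x_i$ take at least two values on $N$. Thus $|Z|\geqslant4$, contrary to $|N|\geqslant3$.

\emph{Case 2: $\sum m_iz_i^2=0$.} By (\ref{eq:nu}) and Lemma~\ref{lem:mom}, there are at least four distinct points $\bar y_i$, $i\in N$. By Lemma~\ref{lem:lines} the lines $L_j$ cover them, and one line does not suffice. So there are exactly four bodies in $N$, with distinct points, and two distinct lines.

At most one point lies on both lines. Hence two of the points, say $\bar y_i$ and $\bar y_k$, lie on the same line and not on the other. By Lemma~\ref{lem:lines}(c), $v_i$ and $v_k$ are proportional, and therefore equal. As $\bar y_i\ne\bar y_k$, this means $z_i=z_k=0$. Then $z$ has at most two nonzero entries, contrary to Lemma~\ref{lem:mom}. \qed

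\section{The two reduced systems}\label{sec:end}

It remains to exclude cases (b) and (c) of Lemma~\ref{lem:forms}.

\subsection{The case $S=gh^T+hg^T$}

\begin{lemma}\label{lem:g}
In case (b) the vector $g$ is constant.
\end{lemma}
\textbf{Proof:}
Suppose $\|g\|>1$ at some place. By (\ref{eq:nonsing}) this place is singular. Let $\gamma$ be an entry of $g$ of largest norm. The symmetric product of two nonzero complex vectors is nonzero, so $\|g\|\,\|h\|=\|S\|=\tau^3$. Put
\[
y_i=(\eps^3\gamma h_i,\ g_i/\gamma),\qquad \bar y_i=(x_i,z_i),\qquad B((x,z),(x',z'))=xz'+zx'.
\]
Both $x$ and $z$ are nonzero, and (\ref{eq:U}) becomes
\begin{equation}\label{eq:U2}
\sum_jm_j\vr_{ij}=\lambda z_i,\qquad \vr_{ij}^3=x_iz_j+z_ix_j\quad(i\neq j),
\end{equation}
for some $\lambda\in\C$. By Lemma~\ref{lem:one}, $x$ and $z$ are independent. By (\ref{eq:rows}), $\sum_jm_jr_{ij}^2y_j=(\eps^3\gamma,0)\equiv0$. So the $y_i$ form a frame. Moreover
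\begin{equation}\label{eq:Iz}
I_i/\gamma\equiv-\tfrac23z_i ,
\end{equation}
and therefore $\ell(g)=0$ and $\ell(h)=1$ give (\ref{eq:mom}).

Let $P=\{i:z_i\ne0\}$ and $Q=N\setminus P$. By (\ref{eq:Iz}), every body of $P$ belongs to a long pair. We need two observations.

\emph{(i) The set $P$ has at least four elements.} Otherwise Lemma~\ref{lem:mom} shows that $|P|=3$, that the three values of $z$ are distinct, and that $Q\ne\emptyset$. Equation (\ref{eq:U2}) at a body of $Q$ gives $\sum_Pm_jw_j=0$ for some cube roots $w_j$ of $z_j$.

So the vector of the three masses is orthogonal to $(w_j)$, $(w_j^3)$ and $(w_j^6)$. The last two conditions express the mass ratios as rational functions of the two ratios of the $w_j$. These two ratios are therefore algebraically independent. But $\det(w_j,w_j^3,w_j^6)=0$ is a nontrivial relation between them.

\emph{(ii) If $i,i',j,j'\in P$ and the four pairs joining $\{i,i'\}$ to $\{j,j'\}$ are long, then $z_i=z_{i'}$ or $z_j=z_{j'}$.} Indeed, $s_{ij}/(g_ig_j)=h_i/g_i+h_j/g_j$, so the alternating sum of these four quotients vanishes. As all four $s$'s are $\equiv-1$, we get $(1/z_i-1/z_{i'})(1/z_j-1/z_{j'})=0$.

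By (i), $|Z|\leqslant2$.

\medskip
\emph{Case 1: $Z=\emptyset$.} By Lemma~\ref{lem:blocks}(b), $P$ lies in one block. This block does not meet $Q$, so it equals $P$. By Lemma~\ref{lem:blocks}(a), $Q\ne\emptyset$.

Suppose the block is isotropic, so that $x=0$ on $P$. Then we may take $Q=\{5,6\}$, and $m_5x_5+m_6x_6=0$. Choose $w_i$ and $\mu_k$ with $w_i^3=z_i$ and $\mu_k^3=m_k^3x_k$. For $i\in P$, equation (\ref{eq:U2}) reads
\[
\zeta_{i5}+\zeta_{i6}\,\mu_6/\mu_5=\lambda w_i^2/\mu_5,\qquad\text{where }(\mu_6/\mu_5)^3=-m_6^2/m_5^2 .
\]
The left side is nonzero. So the ratios of the $z_i$, $i\in P$, are algebraic over $\Q(m_5,m_6)$, and $\sum_Pm_iz_i=0$ is a mass relation.

Suppose instead that $P=X\cup X'$, on lines $x=\pm\beta z$ with $\beta\ne0$. By (\ref{eq:mom}),
\[
\sum_Xm_iz_i^2=\sum_{X'}m_iz_i^2=0,
\]
so $z$ is constant neither on $X$ nor on $X'$. Since $|P|\leqslant5$, we may assume $X=\{1,2\}$. Each $j\in X'$ forms a long pair with body $1$ or body $2$. By the second equation in (\ref{eq:frame}), it does so with both. This contradicts (ii).

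\medskip
\emph{Case 2: $Z=\{5,6\}$.} Then $N=P=\{1,2,3,4\}$. Let $E$ be the leading part of the whole matrix $(r_{ij}^2)$. Its nonzero entries belong to long pairs. By (\ref{eq:frame}) and (\ref{eq:Iz}), there is $\beta\in\C$ with
\[
\sum_jE_{ij}m_j\bar y_j=0,\qquad \sum_jE_{ij}m_j=\beta z_i\qquad(i=1,\dots,6).
\]
By (\ref{eq:mom}), the vectors $\xi\in\C^4$ with $\sum_Nm_j\xi_j\bar y_j=0$ are the combinations of $(1,1,1,1)$ and $z$. So on $N\times N$ we have $E_{ij}=c_0+c_1(z_i+z_j)+c_2z_iz_j$. The diagonal is zero and $z$ takes at least three values, so $c_0=c_1=c_2=0$.

For $i\in N$ and $j\in Z$ write $E_{ij}=a_j+b_jz_i$. With $M_N=\sum_Nm_i$, the row sums give
\[
m_5a_5+m_6a_6=0,\qquad M_Na_5+m_6E_{56}=0,\qquad M_Na_6+m_5E_{56}=0 .
\]
Hence $a_5=a_6=E_{56}=0$, and $b_j\ne0$ for some $j\in Z$. This $j$ forms a long pair with every body of $N$, contrary to Lemma~\ref{lem:lines}(a),(b).

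\medskip
\emph{Case 3: $Z=\{6\}$ and $\max_{i,j\in N}\|r_{ij}^2\|\geqslant\|\gamma\|$.} Lemma~\ref{lem:blocks}(c) gives a block $\{1,2\}\cup\{3,4\}$ with four long pairs. By (ii) we may assume $\bar y_1=\bar y_2$. Then
\[
\sigma_{11}=\sigma_{12}\ne0,\qquad (m_1+m_2)\sigma_{12}+m_5\sigma_{15}=0,\qquad \vr_{25}=\zeta\vr_{15}.
\]
Subtracting the equations (\ref{eq:U2}) for bodies $1$ and $2$ gives $(m_2-m_1)\vr_{12}=(\zeta-1)m_5\vr_{15}$. Its cube yields the mass relation
\[
(m_2-m_1)^3=(1-\zeta)^3m_5^2(m_1+m_2).
\]

\medskip
\emph{Case 4: $Z=\{6\}$ and $\max_{i,j\in N}\|r_{ij}^2\|<\|\gamma\|$.} By (\ref{eq:Iz}), $\{i,6\}$ is long for every $i\in P$. By Lemma~\ref{lem:lines}, $L_6$ contains the points of $P$ but not all points of $N$. So we may take $P=\{1,2,3,4\}$ and $Q=\{5\}$.

The line $L_6$ misses the origin by Lemma~\ref{lem:blocks}(a), and $z$ is not constant on $P$. After multiplying $x$ and $z$ by nonzero constants, and rescaling $\vr$ and $\lambda$, we may assume
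\[
z_4=1,\qquad x_i=1-\alpha z_i\quad(i\in P).
\]
Then $m_5x_5=-M_P$, where $M_P=\sum_Pm_i$. Choose $\mu$ with $\mu^3=-M_Pm_5^2$, and write $m_5\vr_{i5}=\mu w_i$, so that $w_i^3=z_i$. Equations (\ref{eq:U2}) become
\begin{equation}\label{eq:c4}
\sum_{i\in P}m_iw_i=0,\qquad \sum_{j\in P}m_j\vr_{ij}=\lambda z_i-\mu w_i\quad(i\in P).
\end{equation}
Let $k\subset\C$ be the algebraic closure of $\Q(m_1,\dots,m_4)$. We show in turn that the $z_i$, $\alpha$ and $\mu$ lie in $k$. The last of these statements is a mass relation.

The equations $\sum_Pm_iz_i=\sum_Pm_iz_i^2=0$ define a smooth projective conic over $k$. If $z\notin k^4$, then $k(z)$ is its function field. Since $m_2+m_3+m_4\ne0$, the conic meets $z_1=0$ transversally. At such a point $z_2z_3z_4\ne0$, by Lemma~\ref{lem:mom}. So the extension $k(z,w_2,w_3,w_4)$ is unramified there and cannot contain $w_1$. This contradicts the first equation in (\ref{eq:c4}). Thus $z,w\in k^4$.

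Summing the remaining equations in (\ref{eq:c4}) with weights $m_i$ gives
\[
\sum_{i<j\leqslant4}m_im_j\vr_{ij}=0,\qquad \vr_{ij}^3=z_iz_j\Big(\frac1{z_i}+\frac1{z_j}-2\alpha\Big).
\]
Suppose $\alpha\notin k$. Cube roots of linear functions of $\alpha$ with distinct zeros are linearly independent over $k$. So the terms with a given value of $1/z_i+1/z_j$ must cancel among themselves.

If the $z_i$ are distinct, only complementary pairs can share a value, and this happens for at most one partition of $P$. So some term stands alone, which is impossible. If, say, $z_1=z_2$, then $z_1,z_3,z_4$ are distinct by Lemma~\ref{lem:mom}. The pair $\{1,3\}$ then shares its value only with $\{2,3\}$, and we get the mass relation $m_1+\zeta m_2=0$. Thus $\alpha\in k$.

Now (\ref{eq:c4}) gives $\lambda z-\mu w\in k^4$. The vectors $z$ and $w$ are independent, since otherwise all $z_i^2$ would be equal, contrary to $\sum m_iz_i^2=0$. Hence $\mu\in k$.

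\medskip
All cases are contradictory. So $\|g\|\leqslant1$ at every place, and $g$ is constant. \qed

\begin{lemma}\label{lem:b}
Case (b) is impossible.
\end{lemma}
\textbf{Proof:}
We return to the real arc, and restrict it to an interval on which $h$ is analytic. Since $g$ is constant, $\dot s_{ij}=g_i\dot h_j+g_j\dot h_i$. Differentiate the identity $\sum_jm_jr_{ij}^2g_j=\nu=0$, multiply by $m_i\dot h_i$, and sum over $i$. We get
\[
0=\sum_{i<j}m_im_j\,\dot s_{ij}\,\frac{d}{dt}r_{ij}^2=-6\sum_{i<j}m_im_j\frac{\dot r_{ij}^{\,2}}{r_{ij}^3}.
\]
So all distances are constant, a contradiction. \qed

\subsection{The case $g=0$}

\begin{lemma}\label{lem:c}
Case (c) is impossible.
\end{lemma}
\textbf{Proof:}
By (\ref{eq:UI}) the $I_i$ are constant. They are positive, as we see on the real arc.

Fix a singular place. By (\ref{eq:U}), the symmetric matrix $T_{ij}=m_im_j\vr_{ij}$ has zero row sums. By Lemma~\ref{lem:one}, $(\sigma_{ij})$ has rank two. So $\eps^3S$ has a principal $2\times2$ block whose determinant has norm $1$. Diagonalizing this block gives $\eps^3s_{ij}=y_i\cdot y_j$, where the $y_i$ satisfy (\ref{eq:y}) and both their coordinate vectors lie in $\Y$. Since $\ell$ vanishes on $\Y$,
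\[
\sum_jm_jr_{ij}^2y_j=0 .
\]
So the $y_i$ form a frame, with $\kappa=0$. A symmetric $3\times3$ matrix with zero diagonal and zero row sums vanishes. Hence $|N|\geqslant4$.

\medskip
\emph{Case 1: $Z=\emptyset$.} Since $\|I_i\|=1$, every body belongs to a non-short pair. This contradicts Lemma~\ref{lem:blocks}(a),(b).

\medskip
\emph{Case 2: $Z=\{6\}$.} The function
\[
2\sum_{i<j\leqslant5}m_im_jr_{ij}^2=\sum_{i\leqslant5}m_iI_i-m_6I_6
\]
is constant, and it is positive on the real arc. So some pair in $N$ is not short, and Lemma~\ref{lem:blocks}(c) gives a block $\{1,2\}\cup\{3,4\}$.

Let $x_j$ be the component of $\bar y_j$ along the line containing $\bar y_1$ and $\bar y_2$. Then $x_3=x_4=0$, and $\sigma_{ij}=x_ix_j$ for $i=1,2$. The first two row sums of $T$ give $T_{15}=T_{25}=-T_{12}\ne0$. Taking cubes, we get $m_1^3x_1=m_2^3x_2=-m_5^3x_5$. Now $\sum m_jx_j=0$ is the mass relation $u_1+u_2=u_5$.

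\medskip
\emph{Case 3: $Z=\{5,6\}$.} The row sums of $T$ give
\[
T_{12}=T_{34}=a,\qquad T_{13}=T_{24}=b,\qquad T_{14}=T_{23}=c,\qquad a+b+c=0 .
\]
The $4\times4$ matrix $(m_im_j\sigma_{ij})$ has rank two, zero row sums, and off-diagonal entries $u_iu_jT_{ij}^3$. By the matrix-tree theorem,
\begin{equation}\label{eq:tree}
\sum_{\Gamma}\ \prod_{\{i,j\}\in\Gamma}u_iu_jT_{ij}^3=0,
\end{equation}
where $\Gamma$ runs over the spanning trees on $N$. If, say, $c=0$, then $b=-a\ne0$, and (\ref{eq:tree}) reduces to $(m_1^2-m_4^2)(m_2^2-m_3^2)=0$. So $abc\ne0$.

As a polynomial in any one $u_i$, the left side of (\ref{eq:tree}) is a cubic. Its leading coefficient comes from the star at $i$ and equals $(abc)^3\prod_{j\ne i}u_j\ne0$. Therefore:
\begin{itemize}
\item[$(*)$] the point $(a:b:c)$ is not algebraic over the field generated by any three of the masses $m_1,\dots,m_4$.
\end{itemize}

\emph{No two of $\bar y_1,\dots,\bar y_4$ are proportional.} If $\bar y_1$ and $\bar y_2$ were, then $\sigma_{13}\sigma_{24}=\sigma_{14}\sigma_{23}$. This means $b^6=c^6$, contrary to $(*)$.

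For $i\in N$ put $\Phi_i=\sum_{j\in N\setminus\{i\}}m_j\vr_{ij}^{-2}\bar y_j$.

\emph{At most one $\Phi_i$ vanishes.} Suppose $\Phi_3=\Phi_4=0$. The two-dimensional space of $\xi\in\C^4$ with $\sum m_j\xi_j\bar y_j=0$ then contains the three vectors
\[
(\vr_{13}^{-2},\vr_{23}^{-2},0,\vr_{34}^{-2}),\qquad(\vr_{14}^{-2},\vr_{24}^{-2},\vr_{34}^{-2},0),\qquad(1,1,1,1).
\]
It follows that $\vr_{13}^{-2}+\vr_{14}^{-2}=\vr_{34}^{-2}$, that is,
\[
\frac{m_1^2m_3^2}{b^2}+\frac{m_1^2m_4^2}{c^2}=\frac{m_3^2m_4^2}{(b+c)^2}.
\]
This is a nontrivial equation for $b/c$ which does not involve $m_2$, contrary to $(*)$.

With $\pi_j=(1,\eps^{-3}y_j)$ we have $\sum_jm_jr_{ij}^2\pi_j=(I_i,0,0)$. Hence, for $i\in N$,
\[
\eps\sum_{j\in Z}m_jr_{ij}^2\pi_j\equiv(0,-\Phi_i).
\]
By Lemma~\ref{lem:lines}(c), at least three of the four points $\bar y_i$ lie on $L_5\cup L_6$. Moreover, if a point with $\Phi_i\ne0$ lies on only one of the lines, then that line passes through the origin.

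Suppose $L_5\ne L_6$. At most one point lies on both lines, so two points with $\Phi_i\ne0$ each lie on just one line. A line through the origin contains at most one of the four points. So both lines pass through the origin, and then they cannot cover three points.

Hence $L_5=L_6$. By Lemma~\ref{lem:lines}(a) this line contains exactly three of the points, say $\bar y_1,\bar y_2,\bar y_3$, and so $\Phi_4=0$. The line misses the origin. Applying to $\Phi_4$ the linear form which equals $1$ on it, we get $\sum_{j\leqslant3}m_j\vr_{4j}^{-2}=0$, that is,
\[
\frac{m_1^3}{c^2}+\frac{m_2^3}{b^2}+\frac{m_3^3}{(b+c)^2}=0 .
\]
This is a nontrivial equation for $b/c$ which does not involve $m_4$. It contradicts $(*)$. \qed

\subsection{Proofs of the main results}

\textbf{Proof of Theorem~\ref{thm:main}:}
If the theorem fails, we obtain the curve of Section~\ref{sec:places}. Theorem~\ref{thm:nu} and Lemmas~\ref{lem:b} and~\ref{lem:c} exclude all three cases of Lemma~\ref{lem:forms}. \qed

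\noindent\textbf{Proof of Theorem~\ref{thm:alg}:}
The distance vectors of non-planar normalized CCs form a semialgebraic family over the space of positive masses, defined over $\Q$. By cylindrical decomposition \cite{BCR}, its finite fibers have uniformly bounded size. Also, the set $\mathcal E$ of masses with an infinite fiber is described by sign conditions on finitely many nonzero integer polynomials. Let $\Delta$ be their product. If $\Delta(m)\ne0$ for some $m\in\mathcal E$, then $\mathcal E$ contains a neighborhood of $m$. It therefore contains generic masses, contrary to Theorem~\ref{thm:main}. \qed

\end{document}
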